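\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1.}\em}{\smallskip}
\def\E{\mathbb{E}}
\def\I{\mathrm{I}}
\def\Inf{\mathrm{Inf}}
\def\sgn{\mathrm{sgn}}
\def\RR{\mathcal{R}}
\def\eps{\varepsilon}

\title{Threshold Formulas Shrink:\\ Lower Bounds Beyond Nechiporuk at Every Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Random restrictions give the strongest known lower bounds for De Morgan formulas. They have said much less about formulas whose gates are linear threshold functions of unbounded fan-in. We show that these formulas also shrink, with arbitrary real weights and at any depth.
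\begin{itemize}
\item A threshold formula of \emph{any} depth that computes Andreev's function on $51\%$ of its inputs has $\Omega(n^{3/2}/\log^6 n)$ gates and $n^2\cdot 2^{\Omega(\sqrt{\log n})}$ leaves. To our knowledge these are the first super-linear gate bound and the first super-quadratic leaf bound in this model.
\item At depth $o(\log n/\log\log n)$ it has $n^{5/2-o(1)}$ leaves. Formulas of depth four show that the exponents $3/2$ and $5/2$ are optimal.
\item Approximating PARITY takes $\Theta(\sqrt n)$ gates at any depth, and $n^{3/2\pm o(1)}$ leaves at every depth from $2$ to $o(\log n/\log\log n)$. The best previous exponent for the leaves at depth $d$ was $1+\Theta(1/d)$.
\end{itemize}
We extend the Littlewood--Offord restriction method of Kane and Williams from a single gate to an entire formula.
\end{abstract}

\section{Introduction}

A \emph{threshold formula} is a tree whose leaves are variables and whose gates compute functions $\sgn(w_0+\sum_i w_iy_i)$ of their children. The weights are real numbers and the fan-in is unbounded. Such a formula is a neural network in which each neuron's output is used only once.

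For De Morgan formulas, shrinkage under random restrictions~\cite{Sub} combines with Andreev's function~\cite{And} to give a nearly cubic lower bound~\cite{Has,Tal}. Shrinkage persists over every \emph{finite} basis of unate gates~\cite{CZ}, but the exponent for general unate gates of fan-in $k$ tends to the trivial value $1$ as $k$ grows~\cite{Ser}. For threshold gates of unbounded fan-in, the known super-quadratic bounds stop at depth two, or at depth three with a majority gate on top~\cite{KW}. Beyond that, the best bounds we know for a function in $\sf P$ are $\Omega(n)$ gates~\cite{ROS} and the nearly quadratic number of leaves given by Nechiporuk's method~\cite{Nec}. That method cannot pass $n^2$.

Do threshold formulas shrink regardless of their depth, and can one prove super-quadratic lower bounds for them? We answer both questions affirmatively.

\subsection{Our Results}

Let $n=2^{k+1}$. The input to \emph{Andreev's function} $A_n$ is a table $y$ of $2^k$ bits and a string $z$ of $2^k$ bits. We divide $z$ into $k$ blocks of $\lfloor 2^k/k\rfloor$ bits and ignore any remainder. The parities of the blocks form an address, and $A_n$ outputs the entry of $y$ at that address. A formula \emph{approximates} a function if the two agree on at least $51\%$ of all inputs. Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line.

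\begin{theorem}\label{gates}
Every threshold formula that approximates $A_n$ has $\Omega(n^{3/2}/\log^6 n)$ gates.
\end{theorem}

\begin{theorem}\label{depthd}
Every threshold formula of depth $d$ that approximates $A_n$ has at least\linebreak $n^{5/2}/(C\log n)^{3d/2+5}$ leaves.
\end{theorem}

Circuits of depth three compute $A_n$ with $O(n)$ gates~\cite{KW}, so Theorem~\ref{gates} needs the restriction to formulas. Neither exponent can be raised.

\begin{theorem}\label{upper}
Threshold formulas of depth four with $O(n^{3/2}\log n)$ gates and $O(n^{5/2})$ leaves compute $A_n$ on a $1-o(1)$ fraction of its inputs.
\end{theorem}

\paragraph{Removing the Depth Restriction.} Theorem~\ref{depthd} says nothing once $d$ is a large multiple of $\log n/\log\log n$. A different argument passes the quadratic barrier at every depth, although by less than a polynomial factor.

\begin{theorem}\label{anydepth}
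Every threshold formula that approximates $A_n$ has $n^2\cdot2^{\Omega(\sqrt{\log n})}$ leaves.
\end{theorem}

\paragraph{Average Sensitivity and PARITY.} We also bound the average sensitivity $\I(F)$ in three ways.

\begin{theorem}\label{sens}
Let $F$ be a threshold formula on $n$ variables with $G\ge1$ gates, $L\ge2$ leaves and depth $d$. Then
\[
\text{(a) }\ \I(F)\le 4G\sqrt n,\qquad
\text{(b) }\ \I(F)\le L^{2/3}(C\log L)^d,\qquad
\text{(c) }\ \I(F)\le CL\cdot2^{-c\sqrt{\log L}}.
\]
\end{theorem}

\begin{corollary}\label{parity}
A threshold formula of depth $d$ that approximates PARITY has $\Omega(\sqrt n)$ gates, at least $n^{3/2}/(C\log n)^{3d/2}$ leaves, and at least $n\cdot2^{\Omega(\sqrt{\log n})}$ leaves.
\end{corollary}

At depth two, $O(\sqrt n)$ gates and $O(n^{3/2})$ leaves suffice for $99\%$ agreement~\cite{KW}. Thus further layers do not change either exponent until the depth is nearly logarithmic. We also show that (b) must lose a factor exponential in $d$ (Proposition~\ref{gadget}).

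\subsection{Intuition}

Let $\RR_p$ be the random restriction that leaves each variable free with probability $p$ and fixes the others uniformly. Kane and Williams~\cite{KW} deduced two facts from the Littlewood--Offord Lemma. A gate that reads only variables stays non-constant with probability $O(p\sqrt n)$. If it has fan-in $w$, it still depends on two variables with probability $O(wp^{3/2})$. We recover both rates for whole formulas.

\begin{lemma}\label{shrinkG}
Let $F$ be a threshold formula with $G$ gates on $n$ variables, and let $p\le1/2$. For $\rho\sim\RR_p$, the function $F|_\rho$ has a threshold formula with $1+O(p\sqrt n\,G\log^2(2G))$ gates in expectation.
\end{lemma}

\begin{lemma}\label{shrinkL}
Let $F$ be a threshold formula of depth $d$ with $L$ leaves on $n$ variables. Let $N\ge\max(n,L,4)$, and let $p\in[1/N,1]$ be a power of two. One can assign to each restriction $\rho$ a decision tree that outputs a constant or a literal, so that the following holds. For $\rho\sim\RR_p$ and a uniform input, the tree disagrees with $F|_\rho$ with probability at most $N^{-30}$, and it makes at most $p^{3/2}L(C\log N)^{3d/2}$ queries in expectation.
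\end{lemma}

The difficulty is that a gate reads variables and subformulas together. The subformulas may cancel the sum of the variables and hold the gate close to its threshold, so anti-concentration can fail. We handle this in three ways.

To count gates, orient each variable so that its leaves push the gate upward. The gate can then fall only when a subformula pushes it down. Rises and falls are nearly balanced, so the influence of a gate exceeds the total influence of its subformulas only by small error terms.

To count leaves at small depth, we halve the set of free variables one step at a time. Once the decision trees of the subformulas stop reading a variable, they can no longer cancel it. From that step on, Littlewood--Offord applies to it.

At unrestricted depth we cut the formula into pieces. A variable that is influential in only one piece behaves monotonically, and monotone behavior carries little total influence. A variable that is influential in several pieces is counted several times. The concave potential $\sum_j\Inf_j^{1/20}$ drops in both cases.

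\paragraph{Comparison with Earlier Restriction Arguments.} The restriction arguments of \cite{IPS,CSS,ZL} remove one layer at a time and spend a fresh restriction on each, so their exponents decay with the depth. For formulas computing PARITY exactly, Zhou and Li~\cite{ZL} recently proved a bound of $n^{1+26/(39d-40)-o(1)}$ leaves. Corollary~\ref{parity} improves this for every constant $d\ge3$ and holds on average. Their bound is stronger at $d=2$. In our proof, one restriction serves all the layers.

\section{Preliminaries}

Bits are $\pm1$, and $\sgn(0)=1$. The \emph{depth} of a formula is the largest number of gates on a path from the root. Negations and constants are absorbed into the weights. Gates with fewer than two children can be spliced out, so we may assume that a formula with $L\ge1$ leaves has at most $L$ gates.

Put $\partial_jf(x)=\frac12\big(f(x^{j\to1})-f(x^{j\to-1})\big)$. A product measure $\mu$ is \emph{mild} if every bit equals $1$ with probability in $[1/4,3/4]$. For Boolean $f$, let $\Inf_j(f)=\E_\mu|\partial_jf|$ and $\I_\mu(f)=\sum_j\Inf_j(f)$. We write $\I(f)$ when $\mu$ is uniform. For mild $\mu$ and any set $U$ of variables,
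\begin{equation}\label{level1}
\sum_{j\in U}|\E_\mu\partial_jf|\le2\sqrt{|U|}.
\end{equation}
Indeed, $\mathrm{Cov}(f,x_j)=\mathrm{Var}(x_j)\,\E\partial_jf$, so Bessel's inequality gives $\sum_j\mathrm{Var}(x_j)(\E\partial_jf)^2\le1$. Now use $\mathrm{Var}(x_j)\ge3/4$ and Cauchy--Schwarz.

\paragraph{The Littlewood--Offord Lemma.} Let $A(x)=c_0+\sum_ic_ix_i$ with $x$ uniform. Erd\H{o}s~\cite{Erd} proved that $\Pr[|A(x)|\le\lambda]=O(1/\sqrt m)$ whenever $m$ of the coefficients $c_i$, $i\ge1$, satisfy $|c_i|\ge\lambda>0$. We need the following consequence, which is close to results in \cite{Per,CSS}.

\begin{lemma}\label{LO}
Let $J$ contain each index $i\ge1$ with probability $q$, independently of one another and of $x$. For $\theta\ge1$, we have $\Pr\big[\theta\|c_J\|_2>|A(x)|\big]=O(\theta\sqrt q)$.
\end{lemma}

\begin{proof}
Let $V(\lambda)=\sum_{i\ge1}\min(1,c_i^2/\lambda^2)$, extended continuously to $\lambda=0$. For $\lambda>0$ we have $\Pr[|A|\le\lambda]=O(V(\lambda)^{-1/2})$. If at least $V(\lambda)/2$ coefficients have $|c_i|\ge\lambda$, this is Erd\H{o}s's theorem. Otherwise the smaller coefficients have squared norm at least $\lambda^2V(\lambda)/2$, and it follows from the Berry--Esseen theorem. The function $V$ is continuous, non-increasing and constant near $0$. Hence $\Pr[V(|A|)\ge v]=O(v^{-1/2})$ for all $v>0$.

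Fix $x$ and put $\lambda=|A(x)|$. The event in the lemma forces the terms of $V(\lambda)$ indexed by $J$ to sum to at least $\theta^{-2}$. By Markov's inequality this has probability at most $q\theta^2V(\lambda)$. Finally,
$\E\min(1,q\theta^2V(|A|))\le\int_0^1O(\theta\sqrt{q/u})\,du=O(\theta\sqrt q)$.
\end{proof}

\paragraph{Lower Bounds for Random Functions.} Given $s$ Boolean functions of $k$ bits, at most $(2^k+1)^{s+1}$ functions are thresholds of them. This theorem of Roychowdhury, Siu and Orlitsky is stated and reproved in \cite[Section 2]{KW}.

\begin{lemma}\label{random}
A $1-o(1)$ fraction of all functions of $k$ bits agree with no threshold formula of at most $c2^k/k^2$ gates on more than $50.5\%$ of the inputs.
\end{lemma}

\begin{proof}
There are at most $4^G$ ways to arrange $G$ gates in a tree. A gate with $s$ gates as children is a threshold of $s+k$ functions that are already determined. So formulas with at most $G$ gates compute $2^{O(k^2G)}$ functions. Each agrees with a random function on more than $50.5\%$ of the inputs with probability $2^{-\Omega(2^k)}$. Take a union bound.
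\end{proof}

\paragraph{Further Related Work.} Threshold \emph{circuits} of depth $d$ need $n^{1+2^{-O(d)}}$ wires for PARITY~\cite{IPS,ZL}, also on average~\cite{CSS}. The bounds of \cite{KW} were recently extended to sigmoid networks of depth three~\cite{LRWW}. Rossman~\cite{Ros} bounded the average sensitivity of bounded-depth AND/OR formulas. Some of our steps have precedents. The counting of falls in Lemma~\ref{onegate} is modeled on arguments for formulas with few negations~\cite{Mor,GK}. Approximating restricted threshold gates by decision trees is an idea from \cite{CSS,HHTT}. Lemma~\ref{cut} adapts the formula decompositions of \cite{IMZ,Tal}.

\section{Random Restrictions on Threshold Formulas}

\subsection{Gates}

Fix a mild measure, and put $\Theta_j(f)=\Inf_j(f)+|\E\partial_jf|$.

\begin{lemma}\label{onegate}
Let $v=\sgn(g+\sum_iw_iu_i)$, where the $u_i$ are Boolean functions and $g$ is a real function such that $\partial_jg$ is constant. Then $\Theta_j(v)\le2|\E\partial_jv|+\sum_i\Theta_j(u_i)$.
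\end{lemma}

\begin{proof}
Negating $x_j$ and some of the $u_i$ if necessary, assume $\partial_jg\ge0$ and all $w_i\ge0$. Wherever $\partial_jv=-1$, some $\partial_ju_i=-1$. For any Boolean $f$ we have $2\Pr[\partial_jf=-1]=\Inf_j(f)-\E\partial_jf$, which lies between $\Theta_j(f)-2|\E\partial_jf|$ and $\Theta_j(f)$. A union bound completes the proof.
\end{proof}

Apply the lemma at every gate of $F$, with $g$ collecting the bias and the leaves at that gate. We get $\Inf_j(F)\le2\sum_v|\E\partial_jv|$. By \eqref{level1},
\begin{equation}\label{gateinf}
\I_\mu(F)\le4G\sqrt n\qquad\text{for every mild }\mu.
\end{equation}
This proves Theorem~\ref{sens}(a).

Next we pass from influences to exact simplification. Suppose each gate designates at most one of the gates among its children as \emph{heavy}. Its other gate children are \emph{light}. For $b=\pm1$, let $v^b$ be the subformula at $v$ with the heavy child, if there is one, replaced by $b$. Call $v$ \emph{active} under $\rho$ if all its light children become constant, but $v^{+1}$ or $v^{-1}$ does not.

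\begin{lemma}\label{active}
Suppose every leaf of $F$ lies below at most $\lambda$ light gates.
\begin{enumerate}
\item[(i)] If $a$ gates are active under $\rho$, then $F|_\rho$ has a formula with at most $(\lambda+1)a+1$ gates.
\item[(ii)] For $p\le1/2$ and $\rho\sim\RR_p$, we have $\Pr[v\text{ is active}]\le p\sum_b\max_\mu\I_\mu(v^b)$. The maximum is over product measures whose marginals are within $p/2$ of $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A non-constant gate with no non-constant gate below it is active. So every non-constant light gate lies on the path from the root to an active gate, and at most $\lambda a$ gates have a non-constant light child. Keep these gates and the active ones. Any other gate equals a constant, its heavy child, or the negation of that child, and can be spliced out.

(ii) Let $\sigma_j$ be the sign of the total weight of the leaves $x_j$ attached directly to $v$. If the light children are constant, then $v^b|_\rho$ is non-decreasing in each $\sigma_jx_j$. If it is also non-constant, it changes value when all free variables move from $-\sigma_j$ to $\sigma_j$.

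Let each free variable make this move at an independent uniform time in $[0,1]$. At time $s$ the bits are independent, with $\Pr[x_i=\sigma_i]=(1-p)/2+ps$. Call this measure $\mu_s$. The expected number of changes of $v^b$ is $p\int_0^1\I_{\mu_s}(v^b)\,ds$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{shrinkG}]
Let the heavy child be the one with the most gates, so that $\lambda\le\log_2G$. For fixed $b$, each gate occurs in at most $\lambda+1$ of the formulas $v^b$. By \eqref{gateinf} and Lemma~\ref{active}(ii), the expected number of active gates is $O(p\sqrt n\,(\lambda+1)G)$. Now apply Lemma~\ref{active}(i).
\end{proof}

\subsection{Leaves}

Fix $N\ge\max(n,4)$, and let $S:\{\pm1\}^n\to\mathbb R$. A \emph{$p$-scheme} for $S$ assigns to each restriction a decision tree on its free variables. Each terminal node of the tree is labeled by an affine function of the free variables not queried on the way to it. Take $\rho\sim\RR_p$ and a uniform completion $x$. The \emph{cost} of the scheme is the expected number of queries. Its \emph{error} is the probability that the label, evaluated at $x$, differs from $S(x)$.

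Call $S$ \emph{$(K,\eps)$-simple} if it depends on at most $K$ variables and, for each integer $0\le t\le\log_2N$, it has a $2^{-t}$-scheme of cost at most $K2^{-3t/2}$ and error at most $\eps$. A variable is $(1,0)$-simple. An affine combination of $(K_i,\eps_i)$-simple functions is $(\sum K_i,\sum\eps_i)$-simple: run the trees one after another and combine their labels. The next lemma handles the sign.

\begin{lemma}\label{key}
If $S$ is $(K,\eps)$-simple with $\eps\le N^{-30}$, then $\sgn(S)$ is $(CK\log^{3/2}N,\ \eps+N^{-40})$-simple. All the labels can be taken to be constants or literals.
\end{lemma}

\begin{proof}
We may assume $K\ge1$. For $t=0$, query every variable on which $S$ depends. We take the $1$-scheme of $S$ itself to do the same. Now fix $t\ge1$ and put $\tau=10\sqrt{\ln N}$.

\medskip\noindent\emph{The tree.} Run the $2^{-t}$-scheme of $S$, reaching a label $A=c_0+\sum_jc_jx_j$. Order its variables by decreasing $|c_j|$. Let $A_r$ be $c_0$ plus the first $r$ terms, and let $\nu_r$ be the Euclidean norm of the remaining coefficients. Query the variables in this order. Stop at the first $r=r^*\ge0$ with $\nu_r=0$ or $|A_r|>\tau\nu_r$, and output $\sgn(A_r)$.

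Call $x$ \emph{typical} if $|A(x)-A_r(x)|\le\tau\nu_r$ for all $r$. By Hoeffding's inequality this fails with probability at most $2(n+1)e^{-\tau^2/2}\le N^{-40}$. On a typical input the output is $\sgn(A(x))$, which gives the error bound. On such an input we have also stopped by the time $\nu_r\le|A(x)|/(3\tau)$. Since the largest coefficients are removed first,
\begin{equation}\label{greedy}
r^*\le|R|\quad\text{whenever the coefficients $c_j$, $j\notin R$, have norm at most }|A(x)|/(3\tau).
\end{equation}

Finally, in a single pass, replace each node of this second stage that has two terminal children by a terminal node. Its label is the constant or literal that it computes. Each remaining query has a child that was a query before this pass and is reached half as often. So the second stage now costs at most $2\E(r^*-1)_+$. It suffices to prove
\begin{equation}\label{goal}
\E(r^*-1)_+=O(\tau tK2^{-3t/2}).
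\end{equation}

\medskip\noindent\emph{A coupling.} Let $J_0=[n]$, and let $J_s$ keep each element of $J_{s-1}$ independently with probability $1/2$. Let $x$ be uniform and independent of these sets. For $0\le s\le t$, \emph{tree $s$} is the tree that the $2^{-s}$-scheme of $S$ assigns to the free set $J_s$ and the values of $x$ outside it. On input $x$ it queries a set $Q_s$ and reaches a label $A^{(s)}$. Thus $A=A^{(t)}$.

Let $\mathcal G$ be the event that $x$ is typical and each tree $s$ is correct at $x$ and at every point obtained by flipping one variable of $J_s\setminus Q_s$. It fails with probability at most $(t+1)(n+1)\eps+N^{-40}$. Since $r^*\le n$, this failure contributes less than $2^{-3t/2}$ to \eqref{goal}. The flipped points reach the same label as $x$. So on $\mathcal G$ we have $A^{(s)}(x)=S(x)$, and the coefficient of $x_j$ in $A^{(s)}$ is $\partial_jS(x)$ for every $j\in J_s\setminus Q_s$.

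\medskip\noindent\emph{Expensive pairs.} For $1\le b\le t$ and $j\in Q_{b-1}$, let $V_{b,j}$ be the set $J_b\setminus Q_b$ with the variables that tree $b-1$ queries up to and including $x_j$ removed. Call $(b,j)$ \emph{expensive} if $j\in Q_{b-1}\cap J_t$ and the coefficients of $A^{(b)}$ on $V_{b,j}\cap J_t$ have norm greater than $|A^{(b)}(x)|/(3\tau)$.

We claim that on $\mathcal G$ there are at least $r^*-1$ expensive pairs. Let $U$ be the set of variables with a non-zero coefficient in $A$. Each $j\in U$ lies in $Q_0\setminus Q_t$, so we can define $b(j)=1+\max\{s\le t:j\in Q_s\}\in\{1,\dots,t\}$. Let $R$ be the set of $j\in U$ for which $(b(j),j)$ is expensive. If $R=U$, then \eqref{greedy} proves the claim.

Otherwise choose $j^*\in U\setminus R$ with $b=b(j^*)$ as large as possible. Among these, choose the one that tree $b-1$ queries first. Any other $j\in U\setminus R$ lies outside $Q_b$, and tree $b-1$ queries it either after $j^*$ or not at all. Hence $U\setminus(R\cup\{j^*\})\subseteq V_{b,j^*}\cap J_t$. The pair $(b,j^*)$ is not expensive, so \eqref{greedy} gives $r^*\le|R|+1$. This proves the claim.

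\medskip\noindent\emph{Counting the pairs.} Fix $b$ and $j$, and suppose $j\in Q_{b-1}\cap J_t$. Condition on this event, on $J_0,\dots,J_b$, and on $x$ outside $J_b$. Condition also on all answers received by tree $b$, and on the answers received by tree $b-1$ up to and including $x_j$. This fixes $A^{(b)}$ and $V_{b,j}$, and it fixes $x$ exactly on the complement of $V_{b,j}$.

The bits in $V_{b,j}$ are still uniform. Since $j\notin V_{b,j}$, the set $V_{b,j}\cap J_t$ is an independent random subset of density $2^{b-t}$. By Lemma~\ref{LO}, the pair is expensive with conditional probability $O(\tau2^{(b-t)/2})$.

Also, $\E|Q_{b-1}\cap J_t|=2^{b-1-t}\,\E|Q_{b-1}|\le2^{b-1-t}K2^{-3(b-1)/2}$. Multiplying the two bounds, each $b$ contributes $O(\tau K2^{-3t/2})$ expensive pairs in expectation. Summing over $b$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{shrinkL}]
Induct from the leaves upward. At each gate the parameters of the children add, $K$ is multiplied by $C\log^{3/2}N$, and the error grows by $N^{-40}$. There are at most $N$ gates, so the error stays below $N^{-30}$.
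\end{proof}

\section{Tight Bounds for Approximating PARITY}

\begin{proof}[Proof of Theorem~\ref{sens}(b)]
Discard unused variables, so that $n\le L$. Put $N=\max(L,4)$ and $K=L(C\log N)^{3d/2}$. If $K^{2/3}>N$, the claim is trivial. Otherwise let $p$ be the power of two with $K^{-2/3}\le p<2K^{-2/3}$. The trees of Lemma~\ref{shrinkL} then make $O(1)$ queries in expectation.

Except with probability $(n+1)N^{-30}$, the tree is correct at $x$ and at every point obtained by flipping one unqueried free variable. In that case each sensitive free variable is either queried or is the variable in the label. The expected number of sensitive free variables is $p\,\I(F)$. So $p\,\I(F)=O(1)$, and $\I(F)=O(K^{2/3})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{parity}]
If $F$ approximates PARITY, then $\widehat F([n])\ge0.02$, so $\I(F)\ge n\widehat F([n])^2=\Omega(n)$. Apply the three parts of Theorem~\ref{sens}. Part (c) is proved in Section~\ref{sec:any}.
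\end{proof}

The exponent $2/3$ does not survive at logarithmic depth. The gadget below is a truncation of Minnick's circuit for PARITY~\cite{Min}.

\begin{proposition}\label{gadget}
For every even $d$ there is a threshold formula of depth $d$ with $L=2^{\Theta(d)}$ leaves and $\I(F)\ge L^{2/3}\cdot2^{\Omega(d)}$.
\end{proposition}

\begin{proof}
Let $m$ be a large odd constant, $r=\lfloor\sqrt m/2\rfloor$ and $a=(m-1)/2-r$. Let $s$ be the number of ones among $m$ bits. Let $f$ test whether $s-2\sum_{i=1}^r\mathbf 1[s\ge a+2i]\ge a+1$. This is a formula of depth two with $L_0=(r+1)m$ leaves.

Its value changes between $s$ and $s+1$ exactly when $a\le s\le a+2r$. These positions are symmetric and odd in number, so $f$ is balanced. By the central limit theorem, $\I(f)/m$ tends to $\Pr[|Z|\le1]>0.68$ for a standard Gaussian $Z$. Since $2\cdot0.68^{3/2}>1.1$, we have $\I(f)^{3/2}\ge1.1L_0$ for large $m$. Compose $f$ with itself $d/2$ times on disjoint variables. Both the leaf count and the average sensitivity multiply.
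\end{proof}

\section{Lower Bounds for Andreev's Function}

From now on, $p$ is the power of two in $[8k^2/n,16k^2/n)$. We use Andreev's argument in the average-case form of \cite{KW}.

\begin{lemma}\label{andreev}
Let $F$ approximate $A_n$. Suppose that for every table $y$ and every restriction $\rho$ of $z$ there is a threshold formula $F_{y,\rho}$ with the following property. For each $y$ and for $\rho\sim\RR_p$, it has at most $B$ gates in expectation, and it differs from $F|_{y,\rho}$ on an expected $o(1)$ fraction of inputs. Then $B=\Omega(n/\log^2n)$.
\end{lemma}

\begin{proof}
Choose $y$ uniformly. Each block has at least $n/(4k)$ variables, so with probability at least $1-ke^{-2k}$ every block contains a free variable. Keep one in each block and fix the other free variables uniformly. Up to negating its inputs, $A_n$ becomes the $k$-bit function with truth table $y$.

Let $G_0=c2^k/k^2$. The formula $F_{y,\rho}$ has more than $G_0$ gates with probability at most $B/G_0$. By Lemma~\ref{random}, $0.51\le0.505+B/G_0+o(1)$.
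\end{proof}

\begin{reminder}{Theorem~\ref{gates}}
Approximating $A_n$ takes $\Omega(n^{3/2}/\log^6n)$ gates at any depth.
\end{reminder}

\begin{proof}
Assume $G\le n^2$. By Lemma~\ref{shrinkG} we may take $B=1+O(G\log^4n/\sqrt n)$ in Lemma~\ref{andreev}.
\end{proof}

\begin{reminder}{Theorem~\ref{depthd}}
Approximating $A_n$ at depth $d$ takes $n^{5/2}/(C\log n)^{3d/2+5}$ leaves.
\end{reminder}

\begin{proof}
Assume $L\le n^3$, put $N=n^3$, and fix $y$. Apply Lemma~\ref{shrinkL} to the subformula at each gate $v$, and let $L_v$ be its number of leaves. To form $F_{y,\rho}$, replace each topmost gate whose tree makes no query by the label of that tree. This changes the output with probability at most $LN^{-30}$.

A gate survives only if its tree makes a query. This has probability at most $p^{3/2}L_v(C\log n)^{3d/2}$, and $\sum_vL_v\le dL$. So Lemma~\ref{andreev} applies with $B=1+p^{3/2}dL(C\log n)^{3d/2}$.
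\end{proof}

\subsection{Small Formulas for Andreev's Function}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $m=\lfloor2^k/k\rfloor$. Except with probability $k^{-2}$, the number of ones in a block lies in a fixed window of width $O(\sqrt{m\log k})=O(\sqrt n)$. On that window, parity is an alternating sum of $O(\sqrt n)$ threshold gates, each reading $m$ variables.

Write $A_n$ as an OR, over the $2^k$ addresses, of the AND of one table entry and $k$ parity tests. Use a copy of the above formula, or of its negation, for each test. There are $k2^k$ copies, which gives the stated size. All copies for one block err on the same inputs, so the total error is at most $1/k$.
\end{proof}

\section{Super-Quadratic Lower Bounds at Every Depth}\label{sec:any}

A \emph{piece} is a threshold formula in which at most one leaf is a special \emph{hole}. Its \emph{size} is the number of its other leaves. Let $P^+$ and $P^-$ be the formulas obtained by putting $+1$ and $-1$ in the hole. If there is no hole, both equal $P$. Every gate is monotone or anti-monotone in each child. Hence $P^-\le P^+$ everywhere, or $P^+\le P^-$ everywhere.

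\begin{lemma}\label{cut}
Let $F$ be a piece of size at most $L$, and let $1\le\ell\le L$. Then $F$ is computed by a threshold formula with $O(L/\ell)$ gates, the \emph{skeleton}, whose inputs are the hole of $F$ and the functions $P^+,P^-$ of some pieces $P$. These pieces have size at most $\ell$ each and at most $L$ in total. For each $P$, the inputs $P^+$ and $P^-$ are used once each, at the same gate and with equal weights.
\end{lemma}

\begin{proof}
Let $T$ be the tree formed by the root and all nodes whose subformula has size greater than $\ell$ or contains the hole. It has $O(L/\ell)$ terminal nodes, and therefore $O(L/\ell)$ branching nodes. The \emph{load} of a gate of $T$ is the total size of its children outside $T$.

Keep a gate of $T$ if its load exceeds $\ell$, or if it does not have exactly one child in $T$. There are $O(L/\ell)$ kept gates. Each child outside $T$ of a kept gate is a piece without a hole, and we split its weight equally between $P^+$ and $P^-$.

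The other gates of $T$ form $O(L/\ell)$ paths. Divide these greedily into runs of total load at most $\ell$. Two consecutive runs on a path have total load greater than $\ell$, so there are $O(L/\ell)$ runs. A run, together with its children outside $T$, is a piece $P$ whose hole is the node $u$ of $T$ just below the run. As $P^+$ and $P^-$ are comparable, the run equals the single gate $\sgn(P^++P^-\pm u)$ for a suitable sign.
\end{proof}

\subsection{Average Sensitivity}

Put $\alpha=1/20$. For a piece $P$ and a mild measure $\mu$, define
\[
m_j(P)=\Inf_j(P^+)+\Inf_j(P^-),\qquad\Phi(P)=\sum_jm_j(P)^\alpha.
\]
Let $h(s)$ be the supremum of $\Phi(P)/\mathrm{size}(P)$ over all mild measures and all pieces of size at least $s\ge1$. Then $h$ is non-increasing and $h\le2$.

\begin{lemma}\label{step}
If $M\ge2$ and $F$ is a piece of size $L\ge M^{55}$, then
$\Phi(F)/L\le\frac34h(L/M^{55})+O(M^{-1/80})$.
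\end{lemma}

\begin{proof}
Apply Lemma~\ref{cut} with $\ell=L/M$, so that the skeleton has $O(M)$ gates. The ten ranges $(L/M^{5r+5},L/M^{5r}]$ with $1\le r\le10$ are disjoint. So one of them, say $(s,M^5s]$, contains the sizes of pieces whose total size is at most $L/10$. Call these pieces \emph{middle}. Call the pieces below this range \emph{small}, and those above it \emph{large}.

For each variable $x_j$ of $F$, let $P_j$ be a large piece that maximizes $m_j$. Let $y_j$ be the sum of $m_j(P)$ over all middle and large pieces other than $P_j$. We will show that
\begin{equation}\label{main}
m_j(F)\le32y_j+e_j,\qquad\text{where }e_j\ge0\text{ and }\sum_je_j=O(LM^{-1/4}).
\end{equation}

In this proof, a $q$-restriction $\rho$ leaves each variable free with probability $q$ and draws the others from $\mu$. Conditioned on $j$ being free, $\Inf_j(f|_\rho)$ has mean $\Inf_j(f)$. Let $a_j^q(f)$ be the mean of $|\E\,\partial_j(f|_\rho)|$ under the same conditioning. By \eqref{level1} and Jensen's inequality,
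\begin{equation}\label{aterm}
\sum_{j\in U}a_j^q(f)\le2\sqrt{|U|/q}.
\end{equation}
Fix a value for the hole of $F$. For $\beta\in\{\pm1\}^2$, let $H_{j,\beta}$ be the skeleton with the inputs $(P_j^+,P_j^-)$ replaced by $\beta$. If there are no large pieces, let $H_{j,\beta}=F$ and skip Step 2.

\medskip\noindent\emph{Step 1: the other pieces.} Take a $q$-restriction with $q=1/(Ms)$, conditioned on $j$ being free. Call a small piece \emph{crowded} if it contains $x_j$ and another free variable. Each of the $n_j$ small pieces that contain $x_j$ is crowded with probability at most $qs=1/M$.

For a small piece that is not crowded, $\partial_jP^+$ and $\partial_jP^-$ are constant after the restriction. So we may put these inputs into the term $g$ of Lemma~\ref{onegate}. Apply that lemma at every skeleton gate $v$ of $H_{j,\beta}$, use $\Theta_j\le2\Inf_j$ for the remaining inputs, and average over $\rho$. This gives
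\begin{equation}\label{s1}
\Inf_j(H_{j,\beta})\le2y_j+2\sum_va_j^q(v)+4n_j/M.
\end{equation}

\medskip\noindent\emph{Step 2: the piece $P_j$.} Take a $q'$-restriction with $q'=\sqrt M/L$, conditioned on $j$ being free. Except with probability $q'\ell=M^{-1/2}$, no other variable of $P_j$ is free. Then $P_j^+$ and $P_j^-$ are comparable functions of $x_j$ alone, so they do not move in opposite directions when $x_j$ goes from $-1$ to $1$.

The skeleton is monotone or anti-monotone in their sum. Hence there is a sign $\sigma$ such that their move, with all other inputs of the skeleton held fixed, never decreases $\sigma F$. Wherever $\sigma\partial_jF=-1$, we therefore have $\partial_jH_{j,\beta}\ne0$, where $\beta$ is the value of $(P_j^+,P_j^-)$ at $x_j=-1$. Use the identity $\Inf_j(f)=\sigma\E\partial_jf+2\Pr[\sigma\partial_jf=-1]$ for $f=F|_\rho$, and average over $\rho$. This gives
\begin{equation}\label{s2}
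\Inf_j(F)\le a_j^{q'}(F)+M^{-1/2}+2\sum_\beta\Inf_j(H_{j,\beta}).
\end{equation}

\medskip\noindent\emph{Step 3: the error terms.} Substitute \eqref{s1} into \eqref{s2}, and add over the two values of the hole. We get $m_j(F)\le32y_j+e_j$, where $e_j$ collects all the other terms. We sum these over the at most $L$ variables of $F$.

By \eqref{aterm}, the terms $a_j^{q'}(F)$ sum to $O(LM^{-1/4})$. The terms $M^{-1/2}$ and $n_j/M$ sum to $O(LM^{-1/2})$. For the terms $a_j^q(v)$, group the variables according to $P_j$. There are at most $L/(M^5s)$ groups $U$, and within each group only $O(M)$ functions $v$ occur. By \eqref{aterm} and Cauchy--Schwarz, these terms sum to
\[
O(M)\sum_U\sqrt{|U|Ms}\le O(M)\sqrt{\frac{L}{M^5s}\cdot L\cdot Ms}=O(L/M).
\]
This proves \eqref{main}.

\medskip\noindent\emph{Step 4: concavity.} Fix $j$. Let $\gamma_1\ge\gamma_2\ge\cdots$ be the values of $m_j$ on the large pieces, and let $\Gamma=\sum_i\gamma_i^\alpha$. Then $\gamma_i\le(\Gamma/i)^{20}$, so $\sum_{i\ge2}\gamma_i\le2(\Gamma/2)^{20}$. Since $t\mapsto t^\alpha$ is subadditive,
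\[
y_j^\alpha\le2^\alpha\Big(\tfrac12\sum_{P\text{ large}}m_j(P)^\alpha+\sum_{P\text{ middle}}m_j(P)^\alpha\Big).
\]
All middle and large pieces have size greater than $s\ge L/M^{55}$. Therefore
\[
\sum_j(32y_j)^\alpha\le64^{\alpha}\big(\tfrac12+\tfrac1{10}\big)L\,h(L/M^{55})\le\tfrac34L\,h(L/M^{55}).
\]
By H\"older's inequality, $\sum_je_j^\alpha\le L^{1-\alpha}(\sum_je_j)^\alpha=O(LM^{-1/80})$. Adding the last two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sens}(c)]
Lemma~\ref{step} gives $h(M^{55}s)\le\frac34h(s)+O(M^{-1/80})$ for all $s\ge1$. Take $M=2^T$ and iterate $T$ times to get $h(2^{55T^2})\le2(3/4)^T+O(2^{-T/80})$. Since $m_j\le2$, we have $m_j\le2m_j^\alpha$. So every formula $F$ with $L$ leaves satisfies
\begin{equation}\label{leafinf}
\I_\mu(F)\le2\Phi(F)\le CL\cdot2^{-c\sqrt{\log L}}\qquad\text{for every mild }\mu.\qedhere
\end{equation}
\end{proof}

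\subsection{From Sensitivity to Andreev's Function}

\begin{reminder}{Theorem~\ref{anydepth}}
Approximating $A_n$ takes $n^2\cdot2^{\Omega(\sqrt{\log n})}$ leaves at any depth.
\end{reminder}

\begin{proof}
Suppose $F$ has at most $L$ leaves, where $n\le L\le n^3$, and fix the table $y$. Put $p_1=p^{4/5}$, $q=p^{1/5}$ and $\ell=p^{-1/2}$. We sample $\RR_p$ as $\rho_1\sim\RR_{p_1}$ followed by $\rho_2\sim\RR_q$. By \eqref{leafinf}, there is $\eta=2^{-\Omega(\sqrt{\log n})}$ such that every formula with $s\ge1/q$ leaves has $\I_\mu\le\eta s$ for every mild $\mu$.

Apply Lemma~\ref{cut} and attach the formulas $P^+,P^-$ to the skeleton. We call them \emph{branches}. The resulting formula has at most $2L$ leaves. At each skeleton gate $v$, designate as heavy the skeleton child with the most leaves below it. Let $L_v$ be the number of leaves of $v^b$. Each leaf lies below $O(\log n)$ light skeleton gates, so $\sum_vL_v=O(L\log n)$.

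\medskip\noindent\emph{The first restriction.} Call a branch \emph{bad} if $\rho_1$ leaves two of its variables free. Replace every other branch by a constant or a literal. Simplify each bad branch so that it has no more gates than free leaves. A given leaf is free and lies in a bad branch with probability at most $p_1^2\ell$. So the bad branches have at most $2Lp^{11/10}$ gates in expectation. Inside them, designate as heavy the gate child with the most leaves. Lemma~\ref{active} now applies with $\lambda=O(\log n)$.

\medskip\noindent\emph{The second restriction.} A skeleton gate $v$ is active under $\rho_2$ with probability at most $q\sum_b\max_\mu\I_\mu(v^b|_{\rho_1})$, where the marginals of $\mu$ are within $q/2$ of $1/2$. Let $s$ be the number of leaves of $v^b$ that $\rho_1$ leaves free.

If $s\ge1/q$, then $\I_\mu(v^b|_{\rho_1})\le\eta s$. Otherwise, on the free variables of $v^b$, the density of $\mu$ with respect to the uniform measure is at most $(1+q)^{1/q}\le e$. In that case $\I_\mu(v^b|_{\rho_1})\le e\,\I(v^b|_{\rho_1})$.

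Now average over $\rho_1$. We have $\E s=p_1L_v$ and $\E\,\I(v^b|_{\rho_1})=p_1\I(v^b)\le p_1(1/q+\eta L_v)$. So $v$ is active with probability $O(p(1/q+\eta L_v))$. Summing over the $O(L/\ell)$ skeleton gates gives $O(pL(p^{3/10}+\eta\log n))$ active skeleton gates in expectation.

Count every gate of a bad branch as active too. By Lemma~\ref{active}(i), the hypothesis of Lemma~\ref{andreev} holds with
\[
B=1+O(pL\log n)\big(p^{1/10}+\eta\log n\big)=1+pL\cdot2^{-\Omega(\sqrt{\log n})}.
\]
Since $B=\Omega(n/\log^2n)$ and $p=\Theta(\log^2n/n)$, the theorem follows.
\end{proof}

\section{Conclusion}

Several questions remain open.
\begin{enumerate}
\item Is there a constant $c>0$ such that $\I(F)=O(L^{1-c})$ at every depth? The proof of Theorem~\ref{anydepth} would then give $n^{2+\Omega(1)}$ leaves. Proposition~\ref{gadget} shows that $c$ must be smaller than $1/3$.
\item Can the factor $(C\log L)^d$ in Theorem~\ref{sens}(b) be lowered to $C^d$?
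\item How many leaves does a constant-depth threshold formula need to compute PARITY \emph{exactly}? The answer now lies between $n^{3/2-o(1)}$ and $O(n^2)$.
\item Do our lemmas hold under pseudorandom restrictions? That would be a step toward generators for threshold formulas in the style of \cite{IMZ}.
\end{enumerate}

\end{document}
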